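\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\A}{{\mathbf{a}}}
\newcommand{\oA}{{\overline{\A}}}
\newcommand{\e}{{\mathrm{e}}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ai}{Ai}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{The maximum of a super-rough surface in random environment}
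\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the ground state of the integer-valued Gaussian free field in a planar box of side $N$, in an environment made of i.i.d.\ uniformly elliptic conductances and an i.i.d.\ uniform substrate. We prove that its maximum equals
\[\frac{\sqrt2}{3\pi}(\log N)^{3/2}-\frac{3\alpha_1}{2^{11/6}\,5\pi}(\log N)^{5/6}+O\big((\log N)^{1/2+\varepsilon}\big),\]
where $-\alpha_1$ is the largest zero of the Airy function. Neither constant depends on the law of the conductances. The proof combines a determinantal formula for the Laplace transform, quantitative homogenization on the lattice and its dual, and a barrier argument that uses Laplace transforms only.
\end{abstract}

\section{Introduction and statement of results}
\subsection{Overview}
The maximum of the planar Gaussian free field, and of many other log-correlated Gaussian fields, is known up to a random term of order one \cite{BDZ16,DRZ17}. Schweiger and Zeitouni \cite{SZ22} investigated whether this picture is stable under quenched disorder. For i.i.d.\ uniformly elliptic conductances it is: the maximum in a box of side $N$, centered by $\sqrt{2/(\pi\oA)}\,(\log N-\frac38\log\log N)$, converges in law. Here $\oA$ is the homogenized conductivity.

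There is a second classical way to put a planar interface in a random environment, namely to grow it on a disordered substrate. At low temperature this is predicted to produce a glass, the \emph{super-rough} phase, in which heights have variance of order $(\log N)^2$ \cite{CO82,TD90}. We determine the first two terms of the maximum in this phase at zero temperature, with both kinds of disorder present.

Let $V_N=\{0,\dots,N-1\}^2$. Functions on $V_N$ are extended by zero to $\Z^2$. Given conductances $\A$ on the edges of $\Z^2$, set
\[\En(f,g)=\sum_{\{p,q\}\in E(\Z^2)}\A(\{p,q\})(f(p)-f(q))(g(p)-g(q)).\]
Under $\pp$, let $(\omega_v)_{v\in V_N}$ be independent and uniform on $[0,1)$. The \emph{ground state} $\varphi=\varphi^{\A,N}$ is the almost surely unique minimizer of $\En(\varphi,\varphi)$ subject to $\varphi_v\in\omega_v+\Z$ for all $v\in V_N$. Let $-\alpha_1=-2.338\ldots$ be the largest zero of the Airy function $\Ai$.

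\begin{theorem}\label{t:main}
Let the conductances $\A$ be i.i.d.\ with values in $[\Lambda^-,\Lambda^+]\subset(0,\infty)$, and set
\[m_N=\frac{\sqrt2}{3\pi}(\log N)^{3/2}-\frac{3\alpha_1}{2^{11/6}\,5\pi}(\log N)^{5/6}.\]
For almost every $\A$ and every $\varepsilon>0$,
\[\lim_{N\to\infty}\pp\Big(\big|\max_{v\in V_N}\varphi_v-m_N\big|\le(\log N)^{1/2+\varepsilon}\Big)=1.\]
\end{theorem}

Let us explain where $m_N$ comes from. In a log-correlated field all scales contribute the same variance. For $\varphi$, the scale $\e^j$ turns out to contribute about $j/(8\pi^2)$. The conductivity of the lattice enters this number together with that of the dual lattice, and the two cancel. Read from large scales to small ones, $\varphi$ therefore resembles a branching Brownian motion with strictly decreasing variance. In that model the leading particle has to stay close to the front at all times, which costs a correction of relative order $T^{-2/3}$ at time $T$. This slowdown was found by Fang and Zeitouni \cite{FZ12}, and its Airy constant was computed by Maillard and Zeitouni \cite{MZ16} and by Mallein \cite{M15}. Their formula, applied formally to our variance profile, gives $m_N$. For Gaussian fields with a variance profile imposed by hand, see \cite{AO16,F19}. The difficulty here is that $\varphi$ is the solution of an optimization problem. It is not Gaussian, and we have no decomposition into independent scales.

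For numerical studies of the ground state with constant conductances see \cite{ZMS96,RB97}. The exponent $3/2$ appears in heuristics for the optimal energy of a dislocation \cite{ZLF99}. Garban and Sep\'ulveda \cite{GS20} proved a logarithmic lower bound on the variance at high temperature, for every substrate.

\subsection{A determinantal formula and a multiscale decomposition}
Theorem \ref{t:main} rests on two statements about linear functionals of $\varphi$.

Let $F_N$ be the grid graph formed by the $(N+1)^2$ faces of $\Z^2$ that touch $V_N$. We identify each of its edges with the edge of $\Z^2$ that it crosses. For a function $g$ on $V_N$ and an oriented edge $(x,y)$ of $F_N$, let $\theta_g(x,y)$ be the value of $g$ to the left of $(x,y)$ minus the value to the right. This is a divergence-free flow on $F_N$. Put $t_e=\A(e)\theta_g(e)/2$; the orientation of $e$ will not matter. For weights $w$ write $L[w]f(x)=\sum_{y\sim x}w(x,y)(f(x)-f(y))$, and set
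\[L=L[1/\A],\qquad S_g=L[(t\coth t-1)/\A],\qquad A_g=L[\theta_g/2].\]
The matrices $L,S_g$ are symmetric and $A_g$ is antisymmetric. On the functions on $F_N$ with mean zero, define $\sS_g=L^{-1/2}S_gL^{-1/2}$ and $\sA_g=L^{-1/2}A_gL^{-1/2}$.

\begin{theorem}\label{t:det}
For all positive conductances, and all $g$ that are real, or complex with $|t|_\infty<\pi$,
\begin{equation}\label{e:det}
\E\,\e^{\En(g,\varphi)}=\det(I+\sS_g+\sA_g)\prod_e\frac{\sinh t_e}{t_e}.
\end{equation}
Moreover, every real linear functional $X$ of $\varphi$ satisfies
\begin{equation}\label{e:subg}
\E\,\e^X\le\e^{\frac12\Var X}.
\end{equation}
\end{theorem}

From now on $n=\log N$, and $\dist(v)$ is the distance from $v$ to $\Z^2\setminus V_N$. Let $j_*=\lceil C_*\log n\rceil$ with a large constant $C_*$. An integer $t$ is \emph{admissible} for $v$ if $j_*\le t\le\log\dist(v)-10$.

\begin{theorem}\label{t:scales}
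In the setting of Theorem \ref{t:main} there are $C,c,c_0>0$ such that for almost every $\A$ and all large $N$ the following holds. There are probability measures $\nu^v_t$ on $V_N$, for $t$ admissible for $v$, such that
\[\Phi^v_t=\sqrt8\,\pi\sum_p\nu^v_t(p)\varphi_p,\qquad Z^v_j=\Phi^v_{j-1}-\Phi^v_j\]
have the following properties whenever they are defined.
\begin{enumerate}[label=(A.\arabic*)]
\item\label{a:cov} \textbf{(Variance profile)} $\Var Z^v_j=j+O(\log n)$, and $|\Cov(Z^v_i,Z^v_j)|\le C\e^{-c|i-j|}$ for $i\ne j$.
\item\label{a:dec} \textbf{(Decoupling)} If $\dist(v),\dist(v')\ge N/4$, then $|\Cov(Z^{v'}_i,Z^v_j)|\le Cn(\e^i/|v-v'|)^c$.
\item\label{a:ends} \textbf{(Extreme scales and continuity)} We have $\Var\varphi_v\le Cn\log(2\dist(v))$ and
\begin{gather*}
\Var\Phi^v_t\le Cn(\log\dist(v)-t),\qquad\Var(\sqrt8\,\pi\varphi_v-\Phi^v_{j_*})\le C(\log n)^2,\\
\Var(\Phi^v_t-\Phi^{v'}_t)\le Cn^2(|v-v'|\e^{-t})^c\quad\text{if }|v-v'|\le\e^{t-5}.
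\end{gather*}
\item\label{a:gauss} \textbf{(Gaussian approximation)} If $Z=\sum_{j\ge n^{1/3}}(z_jZ^v_j+z'_jZ^{v'}_j)$ with complex coefficients of modulus at most $c_0$, then
\[\E\,\e^Z=\exp\big(\tfrac12\E Z^2+O(|z|_4^4+|z'|_4^4)\big).\]
\end{enumerate}
\end{theorem}

By \ref{a:cov}, macroscopic averages of $\varphi$ fluctuate on the scale $\sqrt{\log N}$. We therefore expect the exponent $1/2$ in Theorem \ref{t:main} to be optimal. Unlike \cite{SZ22}, we do not obtain a limit law, and we do not treat percolation clusters.

\begin{question}
Does the maximum, centered at its median and divided by $\sqrt{\log N}$, converge to a randomly shifted Gumbel law? Does Theorem \ref{t:main} hold on every supercritical percolation cluster? Do the exponents $3/2$ and $5/6$ persist at small positive temperature?
\end{question}

\subsection{Outline of the proofs}
The ground state is uniform on the Voronoi cell of the lattice of integer flows on $F_N$. That cell is tiled by parallelotopes indexed by spanning trees, by a theorem of de Jong and Shokrieh \cite{dJS23} which builds on \cite{ABKS14} and which they used to compute the second moment of the cell. Theorem \ref{t:det} follows from this tiling and the matrix-tree theorem. It shows that the distance of $\En(g,\varphi)$ from a Gaussian is controlled by the fourth Schatten norm of $\sA_g$. We bound that norm by writing $\sA_g$ in terms of a commutator, as in the theory of compensated compactness \cite{CLMS93,JW82}. All this is done in Section \ref{s:ground}.

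Section \ref{s:max} deduces Theorem \ref{t:main} from Theorems \ref{t:det} and \ref{t:scales}. The barrier and the moment method are modelled on \cite{MZ16}. The barrier event involves about $n^{1-\varepsilon}$ scales, and even after exponential tilting its probability is only $\exp(-cn^{1/3})$. A Berry--Esseen bound cannot see such an event. We prove instead a local Gaussian comparison with multiplicative error $1+o(1)$, using band-limited kernels. (Band-limited approximation plays a related role for the zeta function in \cite{ABR20}.)

Theorem \ref{t:scales} is proved in Section \ref{s:hom}. The variance of $\En(g,\varphi)$ is a nonlocal quadratic form in $g$, whose kernel is a Jacobian determinant of the dual Green's function. This kernel does not homogenize pointwise, but its Jacobian structure makes it homogenize weakly.

\subsection{Additional notation and conventions}
Constants $c,C$ may change between occurrences. They depend only on the law of $\A$ and, in Section \ref{s:max}, on $\varepsilon$. We write $|\cdot|_p$ for $\ell^p$ norms, $|\cdot|=|\cdot|_2$, and $\|\cdot\|_p$ for Schatten norms, so that $\|\cdot\|_\infty$ is the operator norm. Euclidean balls $B_r(z)$ are viewed as sets of vertices, faces or edges according to context. ``With high probability'' means with $\pp$-probability tending to one, and $N$ is always large.

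\section{Properties of the ground state}\label{s:ground}
\subsection{Spanning trees, and proof of Theorem \ref{t:det}}
Equip flows on $F_N$ with the inner product $(\theta,\xi)=\sum_e\A(e)\theta(e)\xi(e)$. Let $\Pi$ be the orthogonal projection onto divergence-free flows. Its kernel consists of the flows $(u(x)-u(y))/\A(x,y)$. The map $g\mapsto\theta_g$ is an isometry from $(\R^{V_N},\En)$ onto the divergence-free flows, and it maps $\Z^{V_N}$ onto the lattice $\Gamma$ of integer ones. The flow $\theta_\omega$ is uniform on a fundamental domain of $\Gamma$. Hence $\theta_\varphi$ is uniform on the Voronoi cell
\[\mathcal K=\{\theta=\Pi\theta:\ (\theta,\gamma)\le\tfrac12(\gamma,\gamma)\text{ for all }\gamma\in\Gamma\}.\]
In particular $\varphi$ is centered. Fix a root in $F_N$. For a spanning tree $T$ of $F_N$, oriented towards the root, let $Q_T$ be the set of flows that equal $\frac12$ on $T$ and take values in $[-\frac12,\frac12]$ elsewhere. The next lemma is \cite[Lemma 7.4 and Theorem 7.5]{dJS23}. We include a short proof.

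\begin{lemma}\label{l:tiling}
Choose $T$ with probability proportional to $\prod_{e\in T}\A(e)^{-1}$, and then $\xi$ uniformly in $Q_T$. Then $\Pi\xi$ is uniform on $\mathcal K$.
\end{lemma}
\begin{proof}
Since $|k|\le k^2$ for integers, $\Pi Q_T\subset\mathcal K$. Given $\theta\in\mathcal K$, give the oriented edge $(x,y)$ the cost $\A(x,y)(\frac12-\theta(x,y))$. No cycle has negative cost. Let $u(x)$ be the least cost of a path from $x$ to the root. The flow $\xi(x,y)=\theta(x,y)+(u(x)-u(y))/\A(x,y)$ is at most $\frac12$ on every oriented edge, with equality on a tree $T$ of cheapest paths. So $\theta\in\Pi Q_T$. Conversely, if $\theta=\Pi\xi$ with $\xi$ in the relative interior of $Q_T$, then the paths of $T$ are the only cheapest paths. Hence the sets $\Pi Q_T$ tile $\mathcal K$ up to null sets.

The fundamental cycles $\gamma_e$, $e\notin T$, form a basis of $\Gamma$. So the coordinates $(\theta,\gamma_e)$ define a volume element that does not depend on $T$. For $\theta=\Pi\xi$ with $\xi\in Q_T$ they equal $\A(e)\xi(e)$ plus a constant. The volume of $\Pi Q_T$ is therefore $\prod_{e\notin T}\A(e)$.
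\end{proof}

\begin{proof}[Proof of Theorem \ref{t:det}]
By Lemma \ref{l:tiling}, $\En(g,\varphi)$ has the law of $(\theta_g,\xi)$. In its Laplace transform an edge outside $T$ contributes $\sinh t_e/t_e$. An oriented edge of $T$ contributes, together with its weight,
\[\frac{\e^{t_e}}{\A(e)}=\frac{\sinh t_e}{t_e}\Big(\frac{t_e\coth t_e}{\A(e)}+\frac{\theta_g(e)}2\Big).\]
By the directed matrix-tree theorem, the sum over $T$ of the products of the brackets is a principal minor of $L+S_g+A_g$. The normalization is the same minor of $L$. Both matrices have vanishing row and column sums, so the ratio of the minors is the ratio of the determinants on functions of mean zero. This is \eqref{e:det}.

Let $R_e\le\A(e)$ be the effective resistance across $e$ in the network $(F_N,1/\A)$. Then $\tr\sS_g=\sum_eR_e(t_e\coth t_e-1)/\A(e)$. Expanding \eqref{e:det} to second order gives
\begin{equation}\label{e:var}
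\V(g,g'):=\E\,\En(g,\varphi)\En(g',\varphi)=\sum_e\Big(\frac{\A(e)^2}{12}+\frac{\A(e)R_e}6\Big)\theta_g(e)\theta_{g'}(e)-\tr\sA_g\sA_{g'}.
\end{equation}
For real $g$ we have $\sS_g\ge0$. The determinant in \eqref{e:det} is then $\det(I+\sS_g)\det(I+\mathsf B)$, where $\mathsf B$ is real antisymmetric and $\|\mathsf B\|_2\le\|\sA_g\|_2$. It is therefore at most $\exp(\tr\sS_g+\frac12\|\sA_g\|_2^2)$. Since $t\coth t-1\le t^2/3$ and $\log(\sinh t/t)\le t^2/6$, we obtain \eqref{e:subg}.
\end{proof}

\subsection{Bounds on the determinant}
From here on $\Lambda^-\le\A\le\Lambda^+$.

\begin{lemma}\label{l:cumulant}
If $g$ is complex and $|\theta_g|_\infty+\|\sA_g\|_\infty$ is small enough, then
\[\E\,\e^{\En(g,\varphi)}=\exp\big(\tfrac12\V(g,g)+O(|\theta_g|_4^4+\|\sA_g\|_4^4)\big).\]
\end{lemma}
\begin{proof}
The operator $\sS=\sS_g$ is a diagonal matrix on edges multiplied on both sides by bounded operators. So $\|\sS\|_\infty\le C|\theta_g|_\infty^2$ and $\|\sS\|_2^2\le C|\theta_g|_4^4$. With $\mathsf B=\sS+\sA$ we have
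\[\log\det(I+\mathsf B)=\tr\mathsf B-\tfrac12\tr\mathsf B^2+\tfrac13\tr\mathsf B^3+O(\|\mathsf B\|_4^4).\]
By transposition, $\sA$, $\sS\sA$, $\sS^2\sA$ and $\sA^3$ have trace zero. By H\"older's inequality, $\sS^2$, $\sS^3$ and $\sS\sA^2$ have trace $O(\|\sS\|_2^2+\|\sA\|_4^4)$. It remains to expand $\tr\sS$ and the product in \eqref{e:det} in $t$.
\end{proof}

We need two expressions for $A_g$. For $e=(x,y)$ let $\nabla f(e)=f(y)-f(x)$ and $\bar f(e)=(f(x)+f(y))/2$. As $\theta_g$ is divergence-free, $\sum_e\theta_g\nabla(ff')=0$, and so
\begin{equation}\label{e:A1}
\langle f,A_gf'\rangle=-\sum_e\theta_g(e)\bar f(e)\nabla f'(e).
\end{equation}
Also $A_g=\sum_pg(p)A_p$, where $A_p$ corresponds to the indicator of $p$. Let $f_1,\dots,f_4$ be the values of $f$ on the faces around $p$, listed counterclockwise from the north-east, and let $Df(p)=(f_1-f_3,f_2-f_4)$. Then
\begin{equation}\label{e:A2}
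\langle f,A_pf'\rangle=-\tfrac12\det(Df(p),Df'(p)).
\end{equation}
For affine $f,f'$ this is minus the Jacobian determinant of $(f,f')$.

\begin{lemma}\label{l:crude}
We have $\|\sA_g\|_\infty\le C|g|_\infty$. If $g$ is real and supported in a ball of radius $r\ge2$, then $\|\sA_g\|_2^2\le\V(g,g)\le C\En(g,g)\log r$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{e:A2}. In \eqref{e:A1} we may replace $\bar f(e)$ by $\bar f(e)-f(x_0)$, where $x_0$ is a face in the ball. If $(f^i)$ is an orthonormal basis for $\langle\cdot,L\cdot\rangle$, this gives
\[\|\sA_g\|_2^2\le C\sum_e\theta_g(e)^2\sum_i(\bar f^i(e)-f^i(x_0))^2.\]
Now $\sum_i(f^i(x)-f^i(x_0))^2$ is the effective resistance between $x$ and $x_0$, which is at most $C\log r$.
\end{proof}

\begin{lemma}\label{l:schatten}
Let $\hat g^v_j(p)=1\wedge(j-\log|p-v|)_+$, and let $g=\sum_{j\ge1}z_j\hat g^v_j$ be supported in $V_N$. Then $\|\sA_g\|_4\le C|z|_4$ and $\|\sA_g\|_\infty\le C|z|_\infty$.
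\end{lemma}
\begin{proof}
By reflection and cutoff, functions of mean zero on $F_N$ extend linearly to finitely supported functions on all faces of $\Z^2$, with comparable energy. Let $P$ be the orthogonal projection of $\ell^2(\Z^2;\R^2)$ onto the closure of the range of $D$. The operator $D$ is the gradient on two diagonal copies of $\Z^2$. Hence the entries of $P$ are second differences of the potential kernel, and $|P(p,q)|\le C(1+|p-q|)^{-2}$, see \cite[Section 4.4]{LL10}. Let $\mathsf J$ be the rotation of $\R^2$ by a right angle. Since $\sum_p\det(Df(p),Df'(p))=0$ for finitely supported $f,f'$, we have $P\mathsf JP=0$. Thus $P\mathsf JgP=P\mathsf J[g,P]P$, and by \eqref{e:A2} it suffices to bound the commutator $[g,P]$.

Cut $\Z^2$ into the annuli $\e^{i-1}<|p-v|\le\e^i$ and the innermost ball. For $p$ in annulus $i$ and $q$ in annulus $i+h$, $h\ge0$, the entry of $[g,P]$ is bounded by
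\[C\,\frac{1\wedge(\e^{-i}|p-q|)}{(1+|p-q|)^2}\sum_{l=i}^{i+h}|z_l|.\]
This block has fourth Schatten norm at most $C\e^{-h}\sum_{l=i}^{i+h}|z_l|$. For $h\ge2$ even the Hilbert--Schmidt norm obeys this bound. For $h\le1$, note that the square of the matrix $\e^{-i}(1+|p-q|)^{-1}$ on $B_{\e^{i+1}}(v)$ has entries at most $C\e^{-2i}\log(C\e^i/(1+|p-q|))$, and hence bounded Hilbert--Schmidt norm. For fixed $h$ the blocks have disjoint rows and columns. So for $r\in\{4,\infty\}$ their sum has $\|\cdot\|_r$-norm at most $C(h+1)\e^{-h}|z|_r$. Sum over $h$, and treat the transposed blocks in the same way.
\end{proof}

\section{Asymptotics of the maximum: proof of Theorem \ref{t:main}}\label{s:max}
In this section we assume Theorem \ref{t:scales}. Fix $\varepsilon\in(0,1/20)$ and let $K=\lceil n^\varepsilon\rceil$. Set
\[\mu(j)=\tfrac43j^{3/2}-\tfrac65\,2^{-4/3}\alpha_1j^{5/6},\]
so that $\mu(n)=\sqrt8\,\pi m_N$. We will show that with high probability
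\begin{equation}\label{e:goal}
\big|\sqrt8\,\pi\max_v\varphi_v-\mu(n)\big|\le CK^2\sqrt n.
\end{equation}
As $\varepsilon$ is arbitrary, this proves Theorem \ref{t:main}.

\subsection{A local Gaussian comparison}
Let $j_0$ be the least multiple of $K$ above $n^{1/3}$. A \emph{level} is a multiple of $K$ in $[j_0,n]$. In this section $j,I,J$ denote levels. Note that $\sum_j1/j\le CK^{-1}\log n$. Let $X^v_j=\Phi^v_{j-K}-\Phi^v_j$. By \ref{a:cov},
\begin{equation}\label{e:blockvar}
\Var X^v_j=K(j+O(K)).
\end{equation}
By \ref{a:ends}, \eqref{e:subg} and a union bound, with high probability
\begin{equation}\label{e:cont}
|\Phi^v_j-\Phi^{v'}_j|\le n^{-5}\quad\text{whenever $j$ is admissible for $v,v'$ and }|v-v'|\le\e^{j-K}.
\end{equation}

A \emph{decoupled family} is either a vector $(X^v_j)_{I<j\le J}$, or the concatenation of $(X^v_j)_{j_0<j\le J}$ and $(X^{v'}_j)_{j_0<j\le I}$, where $\dist(v),\dist(v')\ge N/4$ and $|v-v'|\ge\e^{I+K}$. Let $X=(X_i)$ be such a family, where $X_i$ has level $j_i$ and variance $\sigma_i^2$. By \ref{a:cov} and \ref{a:dec}, the off-diagonal part of the covariance matrix has bounded operator norm. So \ref{a:gauss} gives, for complex $z$ with $|z|_\infty\le c_0$,
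\begin{equation}\label{e:laplace}
\E\,\e^{z\cdot X}=\exp\Big(\frac12\sum_i\sigma_i^2z_i^2+\mathcal R(z)\Big),\qquad|\mathcal R(z)|\le C|z|^2+CK|z|_4^4.
\end{equation}

Fix an even Schwartz probability density $\kappa$ whose Fourier transform $\hat\kappa$ is supported in $[-c_0/2,c_0/2]$. For a real vector $x$ define
\[b_i=\frac{x_i}{\sigma_i^2},\qquad H_x=\e^{b\cdot(X-x)}\prod_i\kappa(X_i-x_i),\qquad\gamma(x)=\prod_i\frac{\e^{-x_i^2/2\sigma_i^2}}{\sqrt{2\pi}\sigma_i}.\]

\begin{lemma}\label{l:local}
The following hold uniformly over decoupled families and over $x$.
\begin{itemize}
\item[(i)] If $|x_i|\le c_0Kj_i/4$ for all $i$, then $\E H_x\le C\e^{CK|b|^2}\gamma(x)$.
\item[(ii)] If $|x_i|\le5K\sqrt{j_i}$ for all $i$, then $\E H_x=(1+o(1))\gamma(x)$. Moreover, for every real vector $h$ and every integer $m\ge1$,
\[\E\big[H_x\,(h\cdot(X-x))^{2m}\big]\le C_m|h|^{2m}\gamma(x).\]
\end{itemize}
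\end{lemma}
\begin{proof}
Let $\tau_i$ be independent centered Gaussians of variance $\sigma_i^{-2}$, with expectation $E$. Apply Fourier inversion to each factor $\kappa$ and use \eqref{e:laplace}. The choice of $b$ cancels the oscillating term, and we get
\[\E H_x=\gamma(x)\,E\Big[\e^{\mathcal R(b+\mathrm i\tau)}\prod_i\hat\kappa(\tau_i)\Big].\]
On the support of the product, $|\mathcal R(b+\mathrm i\tau)|\le C|b|^2+CK|b|_4^4+CK|\tau|^2$. Also $E\e^{CK|\tau|^2}=\exp(O(\sum_i1/j_i))=1+o(1)$. This proves (i). In (ii) we have $|b|^2\le CK^{-1}\log n$ and $K|b|_4^4\le C/j_0$. Since $|1-\prod_i\hat\kappa(\tau_i)|\le C|\tau|^2$, the first claim follows.

Inserting $(h\cdot(X-x))^{2m}$ replaces $\prod_i\hat\kappa$ by $\pm(h\cdot\nabla)^{2m}\prod_i\hat\kappa$. Group the derivatives according to the coordinate on which they fall. As $|\hat\kappa|\le1$ and $|\hat\kappa'(t)|\le C|t|$, a group of size one contributes at most $C|h||\tau|$ after summing over the coordinate. A group of size $r\ge2$ contributes at most $C_r|h|^r$. The derivative is thus bounded by $C_m|h|^{2m}(1+|\tau|)^{2m}$, which gives the second claim.
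\end{proof}

\subsection{A barrier estimate}
Put $d_j=\mu(j)-\mu(j-K)$ and $\lambda_j=\mu'(j)/j$. Thus $\lambda_j$ is decreasing and $\lambda_j\sim2/\sqrt j$. Given $x=(x_j)_{I<j\le J}$ and a starting value $U_J$, define the distance to the barrier by
\[U_{j-K}=U_j+d_j-x_j.\]
Summation by parts gives
\begin{equation}\label{e:parts}
\sum_{I<j\le J}\lambda_{j-K}(x_j-d_j)=\lambda_JU_J-\lambda_IU_I+\sum_{I<j\le J}(\lambda_{j-K}-\lambda_j)U_j.
\end{equation}
Let $h_j=2^{-1/3}Kj^{-2/3}$. The function $\mu$ was chosen so that, whenever $w_j=K(j+O(K))$,
\begin{equation}\label{e:balance}
\tfrac12\lambda_{j-K}^2w_j-\lambda_{j-K}d_j=-2K+\alpha_1h_j+O(K^2/j).
\end{equation}

\begin{lemma}\label{l:airy}
Under $P$, let $(x_j)_{I<j\le J}$ be independent centered Gaussians with variances $w_j=K(j+O(K))$. For every $U_J\ge0$,
\begin{equation}\label{e:airyup}
E\big[\e^{-\lambda_IU_I};\,U_j\ge0\text{ for }I<j\le J\big]\le\e^{-2(J-I)-\lambda_JU_J+CK\log n}.
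\end{equation}
There is a starting value $U_J\ge0$, not depending on $(w_j)$, for which
\begin{equation}\label{e:airylow}
E\big[\e^{-\lambda_IU_I};\,0\le U_j\le j^{5/6}\log n\text{ and }|x_j|\le5K\sqrt j\text{ for all }j\big]\ge\e^{-2(J-I)-CK\log n}.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: Change of measure}\\
Let $Q$ be the law under which $x_j$ has mean $\lambda_{j-K}w_j=d_j+O(K^2j^{-1/2})$ and variance $w_j$. Put $y_j=2^{1/3}j^{-5/6}U_j$. Then $(\lambda_{j-K}-\lambda_j)U_j=h_j(1+\eta_j)y_j$ with $\eta_j=O(j^{-2/3})$. By \eqref{e:parts} and \eqref{e:balance},
\begin{equation}\label{e:girsanov}
\e^{-\lambda_IU_I}\frac{\mathrm dP}{\mathrm dQ}=\e^{-2(J-I)-\lambda_JU_J+O(K\log n)}\prod_{I<j\le J}\e^{h_j(\alpha_1-(1+\eta_j)y_j)}.
\end{equation}
Under $Q$ and given $y_j$, the variable $y_{j-K}$ is Gaussian with mean $(1+O(K/j))y_j+O(h_j^2)$ and variance $2h_j(1+O(K/j))$. For $y\ge0$ define
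\[T_jf(y)=\e^{h_j(\alpha_1-(1+\eta_j)y)}E_Q[f(y_{j-K})\mid y_j=y].\]

\emph{Step 2: Super- and subsolutions}\\
Let $\psi(y)=\Ai(y-\alpha_1)$ for $y\ge-1$, continued to a smooth function that is negative on $(-\infty,0)$ and constant near $-\infty$. Then $\psi(0)=0$ and $\psi'(0)>0$. On $(0,\infty)$ the function $\psi$ is positive, decays like $\exp(-cy^{3/2})$, and solves $\psi''=(y-\alpha_1)\psi$. Let $\chi\ge1$ be smooth, equal to $1$ outside $[-1,1]$, with $\chi''(0)+\alpha_1\chi(0)<-2$. Put $\delta_j=Kj^{-1/3}=o(1)$, so that $h_j\delta_j$ is of order $K^2/j$.

Taylor expansion gives, uniformly in $y\ge0$,
\[T_j\psi=\psi+O(h_j^2+K/j)=\psi+o(h_j\delta_j),\qquad T_j\chi\le\chi+h_j(C\psi-1).\]
For the second bound, use $T_j\chi=\chi+h_j(\chi''+(\alpha_1-y)\chi)+o(h_j)$ on $[0,\alpha_1+3]$. The bracket is below $-2$ near $0$, and $\psi$ is bounded below on the rest of this interval. For larger $y$ the exponential factor is at most $\e^{-2h_j}$. Hence $f^\pm_j=\psi\pm\delta_j\chi$ satisfy
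\begin{equation}\label{e:super}
T_jf^+_{j-K}\le f^+_j+h_j\delta_j(C\psi-\tfrac12),\qquad T_jf^-_{j-K}\ge f^-_j-h_j\delta_j(C\psi-\tfrac12).
\end{equation}

\emph{Step 3: Iteration}\\
The function $f^+_{j-K}$ is bounded, and nonnegative on $[-c\delta_j,\infty)$. A step from $y\ge0$ leaves this half-line with probability at most $\e^{-cK}=o(h_j\delta_j)$. So $T_j(f^+_{j-K}1_{[0,\infty)})\le(1+Ch_j\delta_j)f^+_j$. We have $\sum_jh_j\delta_j\le CK\log n$, and $1/n\le f^+_j\le C$ on $[0,\infty)$. Iterate down to level $I+K$, and bound the last factor of the product in \eqref{e:girsanov} by $C$. This gives \eqref{e:airyup}.

Let $T'_j$ be $T_j$ restricted to the event $|x_j|\le5K\sqrt j$, which fails with $Q$-probability at most $\e^{-cK}$. By \eqref{e:super}, $T'_j(f^-_{j-K})_+\ge(1-Ch_j\delta_j)(f^-_j)_+$. The function $(f^-_j)_+$ is bounded and supported in $[0,\log n]$. Start from $y_J=C\delta_J$, with $C$ so large that $f^-_J(y_J)\ge\delta_J$. Then $\lambda_JU_J=O(K)$, and iteration gives \eqref{e:airylow}.
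\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of the upper bound in \eqref{e:goal}]
\emph{Step 1: Preliminaries}\\
By \ref{a:ends} and \eqref{e:subg} there is $c_1>0$ such that, with high probability, $\varphi_v\le m_N/2$ whenever $\log\dist(v)\le2c_1n$. Every other $v$ satisfies $J+2K\le\log\dist(v)<J+3K$ for some level $J\ge c_1n$. We fix $J$; all bounds below survive a union bound over the levels. Let
\[V^J=\{v:J+K\le\log\dist(v)\le J+4K\},\qquad U_J=\frac{n-J+K^2}{\lambda_J}.\]
Then $|V^J|\le C\e^{n+J+4K}$. For $I\le J$, the set $V^J$ has an $\e^{I-K}$-net with at most $C\e^{n+J-2I+6K}$ points. We work on the event \eqref{e:cont}. Using the net with $I=J$ and $\Var\Phi^v_J\le CnK$, we find that with high probability
\begin{equation}\label{e:top}
\max_{v\in V^J}\Phi^v_J\le C\sqrt{nK(n-J+K)}\le\tfrac12\sqrt J(n-J)+CK\sqrt n.
\end{equation}

\emph{Step 2: Large increments and the smallest scales}\\
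Let $\Sigma^v_I=\sum_{I<j\le J}\lambda_{j-K}(X^v_j-d_j)$. Since $\sum_jh_j\le Cn^{1/3}$, \ref{a:cov} and \eqref{e:balance} give
\begin{equation}\label{e:chernoff}
\E\Sigma^v_I+\tfrac12\Var\Sigma^v_I\le-2(J-I)+Cn^{1/3}.
\end{equation}
For $I<j\le J$, adding $\pm c_0X^v_j/9$ to $\Sigma^v_I$ increases the variance by $(1+o(1))c_0^2Kj/81$. So by \eqref{e:subg},
\[\pp\big(\Sigma^v_I\ge n-J-3,\ |X^v_j|\ge c_0Kj/9\big)\le\exp\big(-(n+J-2I)+Cn^{1/3}-cKj\big).\]
As $j\ge n^{1/3}$, this beats the size of the net. Thus with high probability, for all $v\in V^J$ and all $I$,
\begin{equation}\label{e:big}
\Sigma^v_I\ge n-J-2\quad\Longrightarrow\quad|X^v_j|\le c_0Kj/8\ \text{ for all }I<j\le J.
\end{equation}
Next let $Y^v=\sqrt8\,\pi\varphi_v-\Phi^v_{j_0}$, and add $\lambda_{j_0}Y^v$ to $\Sigma^v_{j_0}$. By \ref{a:cov}, the scales between $j_*$ and $j_0$ increase the variance by $O(j_0)$. By \ref{a:ends} and Cauchy--Schwarz, the scales below $j_*$ increase it by $O(\sqrt n\lambda_{j_0}\log n)$. A union bound over all of $V^J$ now shows that with high probability
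\begin{equation}\label{e:bottom}
\Sigma^v_{j_0}+\lambda_{j_0}Y^v\le n-J+Cn^{1/3}\log n\quad\text{for all }v\in V^J.
\end{equation}

\emph{Step 3: First crossings}\\
For $j_0\le I<J$, let $\mathcal A_I$ be the set of $x=(x_j)_{I<j\le J}$ such that $U_I<0$, while $U_j\ge0$ and $|x_j|\le c_0Kj/4$ for $I<j\le J$. Let $H^v_x$ be the weight of the family $(X^v_j)_{I<j\le J}$, and
\[\mathcal N^v_I=\int_{\mathcal A_I}H^v_x\,\e^{K|b|^2}\ud x.\]
The function $\e^{CK|b|^2}\gamma(x)$ is a bounded multiple of a Gaussian density with variances $\sigma_j^2+O(K)$. Lemma \ref{l:local}(i) and \eqref{e:airyup} therefore give $\sum_{v\in V^J}\E\mathcal N^v_I\le\e^{2I-K^2+CK\log n}$. Hence with high probability
\begin{equation}\label{e:cross}
\sum_{v\in V^J}\mathcal N^v_I\le\e^{2I-3K}\quad\text{for all }I.
\end{equation}

\emph{Step 4: Removing the kernel}\\
From now on $\varphi$ is fixed and satisfies \eqref{e:cont}, \eqref{e:top} and \eqref{e:big}--\eqref{e:cross}. Under an auxiliary law $P'$, let $u_j$ be i.i.d.\ with density $\kappa$. As $\kappa$ is centered and has all moments, $P'(|h\cdot u|>K^{1/4}|h|)\le n^{-5}$ for every fixed vector $h$. Let $x=X^v-u$, restricted to $I<j\le J$. Apply the last bound to the coordinate vectors and to $h_j=X^v_j/\sigma_j^2$. Outside an event of probability $n^{-3}$ we obtain
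\[b\cdot u=h\cdot u-\sum_ju_j^2/\sigma_j^2\ge-K^{1/4}|b|-o(1)\ge-1-K|b|^2.\]
Consequently
\[P'(X^v-u\in\mathcal A_I)\le n^{-3}+\e\,\mathcal N^v_I.\]

Now let $J+2K\le\log\dist(v)<J+3K$. By \eqref{e:cross} there is $v'\in V^J$ within distance $\e^{I-K}$ of $v$ with $\mathcal N^{v'}_I\le\e^{-K}$. By \eqref{e:cont}, the laws of $X^v-u$ and $X^{v'}-u$ on the levels above $I$ are within $Cn^{-4}$ in total variation. Hence $P'(X^v-u\in\mathcal A_I)\le3n^{-3}$ for every $I$. We can therefore choose $u$ such that $x=X^v-u$ lies in none of the sets $\mathcal A_I$, and such that
\[|u|_\infty\le K^{1/4},\qquad\Big|\sum_ju_j\Big|\le\sqrt n,\qquad\max_I\Big|\sum_{j>I}\lambda_{j-K}u_j\Big|\le1.\]

The path $U$ of this $x$ is nonnegative. Indeed, suppose that $I$ is the largest level with $U_I<0$. Then $\Sigma^v_I\ge\lambda_JU_J-1\ge n-J-1$ by \eqref{e:parts}. So \eqref{e:big} gives $x\in\mathcal A_I$, a contradiction.

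Now \eqref{e:parts} gives $\Sigma^v_{j_0}\ge n-J-1-\lambda_{j_0}U_{j_0}$. By \eqref{e:bottom}, $Y^v-U_{j_0}\le C\sqrt n\log n$. Therefore
\begin{align*}
\sqrt8\,\pi\varphi_v&=\Phi^v_J+\mu(J)-\mu(j_0)+U_J+\sum_ju_j+(Y^v-U_{j_0})\\
&\le\mu(J)+\tfrac32\sqrt J(n-J)+CK^2\sqrt n\le\mu(n)+CK^2\sqrt n,
\end{align*}
where we used \eqref{e:top}, $\lambda_J\ge J^{-1/2}$, and $\mu'\ge\frac32\sqrt J$ on $[J,n]$.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of the lower bound in \eqref{e:goal}]
\emph{Step 1: First moment}\\
Let $V'=\{v:\dist(v)\ge N/4\}$, and let $J$ be the largest level below $n-K^2$. Take $I=j_0$ and the starting value $U_J$ from \eqref{e:airylow}, and let $F(x)$ be the function integrated there, including the indicator. For $v\in V'$ consider the family $(X^v_j)_{j_0<j\le J}$, with weight $H^v_x$ and density $\gamma^v$. Define
\[W_v=\int F(x)H^v_x\,1\Big\{\Big|\sum_j(X^v_j-x_j)\Big|\le\sqrt n,\ \max_I\Big|\sum_{j>I}b_j(X^v_j-x_j)\Big|\le1\Big\}\ud x\]
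and $p_v=\int F\gamma^v$. There are at most $n/K$ levels, and $|b|^2\le CK^{-1}\log n$ on the support of $F$. By Lemma \ref{l:local}(ii) with $m$ large and Markov's inequality, the indicator removes only a fraction $o(1)$ of $\E H^v_x$. With \eqref{e:blockvar} and \eqref{e:airylow} we get
\begin{equation}\label{e:first}
\E W_v=(1+o(1))p_v,\qquad\sum_{v\in V'}p_v\ge\e^{2j_0+K^2}.
\end{equation}

\emph{Step 2: Second moment}\\
If $|v-v'|\ge\e^{J+K}$, the families at $v$ and $v'$ together are decoupled, with weight $H^v_xH^{v'}_{x'}$. So $\E W_vW_{v'}\le(1+o(1))p_vp_{v'}$.

Otherwise let $I<J$ be the largest level with $|v-v'|\ge\e^{I+K}$, or $I=j_0$ if there is none. For $x'=(x_j)_{j_0<j\le I}$ and an integer $s\ge0$, start a path at $U_I=s$. Let $F^s(x')$ be $\e^{-\lambda_{j_0}U_{j_0}}$ times the indicator that this path is nonnegative and that $|x_j|\le5K\sqrt j$ throughout. Rounding $U_I$ upwards shows $F(x)\le C\sum_{s\le n}F^s(x')$. In $W_{v'}$, the levels above $I$ contribute at most $\e$ to the exponential factor of $H^{v'}_x$, and their kernels integrate to one. Hence
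\[W_{v'}\le C\sum_{s\le n}\int F^s(x')H^{v'}_{x'}\ud x'.\]
(For $I=j_0$ this reads $W_{v'}\le Cn$.) Lemma \ref{l:local}(ii) and \eqref{e:airyup} now give
\[\E W_vW_{v'}\le p_v\,\e^{-2(I-j_0)+CK\log n}.\]
Given $v$ and $I$ there are at most $C\e^{2I+4K}$ choices of $v'$. So these pairs contribute at most $\e^{2j_0+CK\log n}\sum_vp_v$ in total. By \eqref{e:first} this is $o((\sum_vp_v)^2)$. By Chebyshev's inequality, with high probability $W_v>0$ for some $v\in V'$.

\emph{Step 3: Conclusion}\\
For such a $v$,
\[\Phi^v_{j_0}-\Phi^v_J\ge\mu(J)-\mu(j_0)-j_0^{5/6}\log n-\sqrt n\ge\mu(n)-CK^2\sqrt n.\]
We have $\Var\Phi^v_J\le CnK^2$, and $V'$ has an $\e^{J-K}$-net of size $\e^{CK^2}$. By \eqref{e:subg} and \eqref{e:cont}, $\min_{v\in V'}\Phi^v_J\ge-CK^2\sqrt n$ with high probability. Finally $\sqrt8\,\pi\max\varphi\ge\Phi^v_{j_0}$, because $\nu^v_{j_0}$ is a probability measure.
\end{proof}

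\section{Covariance estimates, and proof of Theorem \ref{t:scales}}\label{s:hom}
\subsection{Homogenization on the lattice and its dual}
Let $\Delta_\A u(p)=\sum_{q\sim p}\A(\{p,q\})(u(q)-u(p))$. Everything in this subsection applies both to $\A$ on $\Z^2$ and to the i.i.d.\ conductances $1/\A$ on the dual lattice. By the classical duality of Keller and Dykhne, the homogenized conductivity of the latter is $1/\oA$. Indeed, harmonic conjugation exchanges the mean gradient and the mean flux of a corrected affine function, up to a rotation.

We first recall three deterministic estimates. If $u$ is harmonic in $B_{2R}$ and $1\le r\le R$, then
\begin{equation}\label{e:elliptic}
\sum_{B_R}|\nabla u|^2\le\frac C{R^2}\sum_{B_{2R}}u^2,\qquad\osc_{B_r}u\le C\Big(\frac rR\Big)^c\osc_{B_R}u,\qquad(\osc_{B_R}u)^2\le C\sum_{B_{2R}}|\nabla u|^2.
\end{equation}
These are Caccioppoli's inequality, H\"older regularity \cite{D97} and the Courant--Lebesgue lemma. The last uses only the maximum principle, so it also holds for monotone functions of $u$.

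Next, there are $C_0,\delta>0$ such that almost surely, for all large $N$, all $z\in B_{2N}(0)$ and $\rho=n^{C_0}$, the following hold.
\begin{enumerate}[label=(H.\arabic*)]
\item\label{h:green} There is a function $\ell_z$ on the lattice with $\Delta_\A\ell_z=2\pi\oA\,1_{\{z\}}$ and $|\ell_z(p)-\log|p-z||\le C|p-z|^{-3/4}$ for $|p-z|\ge\rho$.
\item\label{h:lip} If $u$ is harmonic in $B_R(z)$ and $\rho\le r\le R$, then $\osc_{B_r(z)}u\le C(r/R)\osc_{B_R(z)}u$.
\item\label{h:corr} For each $\beta\in\R^2$ there is a harmonic function $u$ with $|u(p)-\beta\cdot(p-z)|\le C|\beta|r^{1-\delta}$ on $B_r(z)$ for all $r\ge\rho$.
\end{enumerate}
Statement \ref{h:green} is \cite[Theorem 1.2]{DG21}, in the form given in \cite[Section 4.1]{SZ22}. Statements \ref{h:lip} and \ref{h:corr} are contained in \cite[Theorem 2]{AD18}. They are given there in $L^2$, and the uniform versions follow from \eqref{e:elliptic} after decreasing $\delta$. In these references the estimates hold above a random scale with stretched exponential tails. By the Borel--Cantelli lemma that scale is eventually below $\rho$ at all $z\in B_{2N}(0)$. We fix such an environment, and take $C_*$ large compared with $C_0$.

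\subsection{Proof of Theorem \ref{t:scales}, first part}
For $-\infty\le s<t$ define
\[g^v_{s,t}=\frac{\sqrt2}{\oA}\int_s^t1\{\ell_v<r\}\ud r,\qquad g^v_j=g^v_{j-1,j},\qquad\nu^v_t=\frac{\Delta_\A(\ell_v\vee t)}{2\pi\oA}.\]
Since $\ell_v$ is subharmonic, $\nu^v_t\ge0$. We have $-\Delta_\A g^v_{-\infty,t}=\sqrt8\,\pi(1_{\{v\}}-\nu^v_t)$, so $\nu^v_t$ has mass one. For admissible $t$ it is supported near the circle $|p-v|=\e^t$, and
\[Z^v_j=\En(g^v_j,\varphi),\qquad\sqrt8\,\pi\varphi_v-\Phi^v_t=\En(g^v_{-\infty,t},\varphi).\]
As $g=g^v_{s,t}$ is a decreasing Lipschitz function of $\ell_v$,
\begin{equation}\label{e:energy}
\En(g,g)\le-C\En(g,\ell_v)\le Cg(v)\le C(t-s).
\end{equation}
By \ref{h:green} and the maximum principle, for $j\ge j_*$ the function $g^v_j$ is constant on $B_{\e^{j-2}}(v)$, vanishes outside $B_{\e^{j+1}}(v)$, and satisfies
\begin{equation}\label{e:close}
\big|g^v_j-\sqrt2\,\hat g^v_j/\oA\big|_\infty\le C\e^{-3j/4}.
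\end{equation}

\begin{proof}[Proof of \ref{a:gauss} and \ref{a:ends}]
\emph{Step 1: Verification of \ref{a:gauss}}\\
The difference in \eqref{e:close} has bounded energy. By Lemma \ref{l:crude} and the inequality $\|\cdot\|_4^2\le\|\cdot\|_\infty\|\cdot\|_2$, its operator $\sA$ has fourth Schatten norm at most $Cn^{1/4}\e^{-3j/8}$. In the same way $|\theta_{g^v_j}|_4\le C\e^{-3j/8}$. Both bounds sum to $o(1)$ over $j\ge n^{1/3}$. For $g=\sum_j(z_jg^v_j+z'_jg^{v'}_j)$ and $r\in\{4,\infty\}$, Lemma \ref{l:schatten} therefore gives $|\theta_g|_r+\|\sA_g\|_r\le C(|z|_r+|z'|_r)$. Now apply Lemma \ref{l:cumulant}.

\emph{Step 2: Verification of \ref{a:ends}}\\
By Lemma \ref{l:crude}, $\Var\langle\nu,\varphi\rangle\le CnM$ whenever $\langle\nu,f\rangle^2\le M\En(f,f)$ for all $f$ on $V_N$. For $\nu=1_{\{v\}}$ we can take $M=C\log(2\dist(v))$, by comparison with unit conductances.

For $\nu=\nu^v_t$, let $t'$ be the largest admissible integer. Let $\zeta$ be a Lipschitz cutoff that equals one on $B_{\e^{t'+1}}(v)$ and vanishes outside $B_{\e^{t'+2}}(v)$. Then
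\[\sqrt8\,\pi\langle\nu^v_t,f\rangle=\En(g^v_{t,t'},f)+\En(g^v_{t',t'+3},\zeta f).\]
Hardy's inequality $\sum f^2/\dist^2\le C\En(f,f)$ gives $\En(\zeta f,\zeta f)\le C\En(f,f)$. By \eqref{e:energy} we can take $M=C(1+t'-t)$.

The function $g=g^v_{-\infty,j_*}$ is supported in $B_{\e^{j_*+1}}(v)$, so $g(v)^2\le Cj_*\En(g,g)$. With \eqref{e:energy} this gives $\En(g,g)\le Cj_*$. Lemma \ref{l:crude} then gives $\V(g,g)\le Cj_*^2$.

For the continuity estimate let $v\ne v'$ and $\vartheta=(|v-v'|\e^{-t})^{3/4}$. We can take for $M$ a constant times the energy of $\ell_v\vee t-\ell_{v'}\vee t$ on the edges meeting $V_N$. Outside $B_{\e^{t-2}}(v)$, the function $\ell_v-\ell_{v'}$ is harmonic and $O(\vartheta)$. By Caccioppoli's inequality on dyadic annuli, the edges on which both $\ell_v$ and $\ell_{v'}$ are at least $t$ contribute at most $Cn\vartheta^2$. Edges on which both are at most $t$ contribute nothing. On the remaining edges both functions are within $C\vartheta$ of $t$, and by \eqref{e:energy} these contribute at most $C\vartheta$.
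\end{proof}

\subsection{The covariance kernel}
Let $G=L^{-1}$ on functions of mean zero, extended by zero on constants. Add to $V_N$ a point $\partial$, at which all $g$ vanish, and put $A_\partial=-\sum_{p\in V_N}A_p$. Define
\[\J(p,q)=\tr(A_pGA_qG),\qquad p,q\in V_N\cup\{\partial\}.\]
This kernel is symmetric and its rows sum to zero. So the last term in \eqref{e:var} is
\begin{equation}\label{e:kernel}
-\tr\sA_g\sA_{g'}=\frac12\sum_{p,q}(g(p)-g(q))(g'(p)-g'(q))\J(p,q).
\end{equation}
The point $\partial$ is considered to lie outside every ball.

\begin{lemma}\label{l:tail}
If $r\ge1$ and $100r\le d\le\dist(z)$, then
\[\sum_{p\in B_r(z)}\sum_{q\notin B_d(z)}|\J(p,q)|\le C\sum_{e\in B_{2r}(z)}\sum_{e'\notin B_{d/2}(z)}|\nabla_e\nabla_{e'}G|^2\le C(r/d)^c.\]
\end{lemma}
\begin{proof}
By \eqref{e:A2}, $\J(p,q)=\pm\langle f,A_qf'\rangle$, where $f,f'$ are the two components of $D$ applied to the first variable of $G$ at $p$. For $q\in V_N$, a second use of \eqref{e:A2} gives
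\begin{equation}\label{e:Jpoint}
|\J(p,q)|\le C\sum_{e\ni p,\,e'\ni q}|\nabla_e\nabla_{e'}G|^2\le C.
\end{equation}
The form $\langle f,A_\partial f'\rangle$ involves only the values of $f,f'$ on the boundary of $F_N$. By \eqref{e:A2} it is at most $C|\nabla\tilde f||\nabla\tilde f'|$ for any $\tilde f,\tilde f'$ with these boundary values. Interpolating to a constant across $B_{3d/4}(z)\setminus B_{d/2}(z)$ and using Poincar\'e's inequality, we can bound this by the energies of $f,f'$ outside $B_{d/2}(z)$. This proves the first inequality.

Let $u_{e'}(x)=\nabla_{e'}G(x,\cdot)$. If $|h|=1$ and $h$ is supported outside $B_{d/2}(z)$, then $\sum_{e'}h_{e'}u_{e'}$ has bounded energy and is harmonic in $B_{d/3}(z)$. By \eqref{e:elliptic}, its oscillation on $B_{4r}(z)$ is at most $C(r/d)^c$. Optimizing over $h$ gives $\sum_{e'}(u_{e'}(x)-u_{e'}(y))^2\le C(r/d)^{2c}$ for $x,y\in B_{4r}(z)$. Apply Caccioppoli's inequality to each $u_{e'}-u_{e'}(y)$ and sum over $e'$.
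\end{proof}

The next lemma is the weak homogenization of $\J$.

\begin{lemma}\label{l:weak}
There is $C_1$ with the following property. Let $n^{C_1}\le d\le n^{-C_1}\dist(z)$. Let $\Psi(p,q)$ be supported where $p,q\in B_{10d}(z)$ and $|p-q|\ge d/10$, with $|\Psi|+d^2|\nabla_p\nabla_q\Psi|\le1$. Then
\[\sum_{p,q}\Psi(p,q)\J(p,q)=\sum_{p,q}\Psi(p,q)\frac{\oA^2}{2\pi^2|p-q|^4}+O(1/n).\]
\end{lemma}
\begin{proof}
For kernels $M,M'$ on $F_N$ let $\mathcal B(M,M')=\sum_{p,q}\Psi(p,q)\tr(A_pMA_qM'^{\,T})$. This bilinear form is symmetric, and it vanishes if $M$ depends on only one of its two variables. Applying \eqref{e:A1} in each variable gives
\begin{equation}\label{e:B}
|\mathcal B(M,M')|\le|M|_\infty\,|\nabla\nabla\Psi|\,|\nabla\nabla M'|\le C|M|_\infty|\nabla\nabla M'|,
\end{equation}
with norms taken within distance $2$ of the support of $\Psi$.

Let $\bar G(x,y)=-\frac\oA{2\pi}\log|x-y|$. We claim that on this set $G-\bar G$ is $O(1/n)$, up to functions of one variable. Let $\ell^*_y$ be the function from \ref{h:green} for the dual lattice, and $M(x,y)=G(x,y)+\frac\oA{2\pi}\ell^*_y(x)$. For $y,y'\in B_{11d}(z)$, the function $M(\cdot,y)-M(\cdot,y')$ is harmonic in $B_{\dist(z)/2}(z)$. Its oscillation on the boundary of that ball is at most $Cn$. This follows from \ref{h:green} and the fact that the oscillation of $G(\cdot,y)-G(\cdot,y')$ is an effective resistance. By \eqref{e:elliptic}, its oscillation on $B_{11d}(z)$ is at most $Cn^{1-cC_1}$. Together with \ref{h:green} this proves the claim.

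By Lemma \ref{l:tail} and a covering by boundedly many balls, $|\nabla\nabla G|\le C$ on our set. The same holds for $\bar G$. So \eqref{e:B} gives
\[\mathcal B(G,G)-\mathcal B(\bar G,\bar G)=\mathcal B(G-\bar G,G+\bar G)=O(1/n).\]
Finally, by \eqref{e:A2} and Taylor's formula,
\[\tr(A_p\bar GA_q\bar G)=-2\det\big(\partial_{x_a}\partial_{y_b}\bar G(p,q)\big)_{a,b}+O(d^{-5})=\frac{\oA^2}{2\pi^2|p-q|^4}+O(d^{-5}).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{t:scales}, second part}
\begin{proof}[Proof of \ref{a:cov} and \ref{a:dec}]
\emph{Step 1: Separated scales, and verification of \ref{a:dec}}\\
Suppose that $g'$ is supported in $B_r(z)$, that $g$ is constant on $B_d(z)$, and that $100r\le d\le\dist(z)$. The first term of \eqref{e:var} vanishes. By \eqref{e:kernel} and Lemma \ref{l:tail},
\begin{equation}\label{e:sep}
|\V(g,g')|\le C|g|_\infty|g'|_\infty(r/d)^c.
\end{equation}
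This gives the second part of \ref{a:cov} when $|i-j|\ge10$.

For \ref{a:dec}, write $|v-v'|=\e^{i+s}$. By Lemma \ref{l:crude} we may assume that $s$ is large. Let $d=\e^{i+s/2}$. On $B_{4d}(v')$ the function $\ell_v$ is harmonic, with oscillation $O(\e^{-s/2})$. Let $\zeta$ be a cutoff between $B_d(v')$ and $B_{2d}(v')$. By Caccioppoli's inequality, $\zeta\,(g^v_j-g^v_j(v'))$ has energy $O(\e^{-s})$. By Lemma \ref{l:crude}, its pairing with $g^{v'}_i$ under $\V$ is $O(n\e^{-s/2})$. The rest of $g^v_j$ is constant on $B_d(v')$, and \eqref{e:sep} applies to it.

\emph{Step 2: Neighbouring scales}\\
Let $g=g^v_j$ and $g'=g^v_i$ with $0\le j-i<10$. The first term of \eqref{e:var} is $O(1)$. By Lemma \ref{l:tail}, so is the part of \eqref{e:kernel} where one of the points is $\partial$ or $|p-q|\ge\e^{j-30}$. Choose a smooth $\eta\ge0$ supported in $[-1,1]$ with $\sum_{k\in\Z}\eta(\cdot-k)=1$. Let $\mathcal T_k$ be the sum \eqref{e:kernel} over $p,q\in V_N$ with the factor $\eta(\log|p-q|-k)$ inserted. Then
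\begin{equation}\label{e:Tsum}
\V(g,g')=\sum_{0\le k\le j-20}\mathcal T_k+O(1).
\end{equation}
By Lemma \ref{l:tail}, or by \eqref{e:Jpoint} for bounded $k$,
\begin{equation}\label{e:Tk}
|\mathcal T_k|\le C\sum_B\osc_Bg\,\osc_Bg',
\end{equation}
where $B$ runs through a family of balls of radius $10\e^k$ with bounded overlap. By \eqref{e:elliptic} and \eqref{e:energy}, $\mathcal T_k=O(1)$.

If $i<j$, a ball contributes to \eqref{e:Tk} only if $\ell_v$ takes values on both sides of $i$ in it. On the doubled ball we then have $|\ell_v-i|\le\vartheta:=C(\e^{k-j}+\e^{-3j/4})$. By \eqref{e:elliptic}, and \eqref{e:energy} for $g^v_{i-\vartheta,i+\vartheta}$, we get $|\mathcal T_k|\le C\vartheta$. These bounds have bounded sum, which completes the second part of \ref{a:cov}.

\emph{Step 3: The variance}\\
Let $i=j$. In view of \eqref{e:Tsum} and $\mathcal T_k=O(1)$, it suffices to show that for a large constant $C_2$,
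\begin{equation}\label{e:one}
\mathcal T_k=1+O(1/n)\quad\text{if }C_2\log n\le k\le j-C_2\log n.
\end{equation}
Let $d=\e^k$. Split $\mathcal T_k$ with a smooth partition of unity $(\zeta_z(p))_z$ at scale $d$, with $\zeta_z$ supported in $B_d(z)$. The points $z$ for which $\log|z-v|$ is within $1/n$ of $j-1$ or of $j$ contribute $O(1/n)$, as in Step 2. Of the other points, only those with $j-1<\log|z-v|<j$ contribute. Near such a point, $g$ equals $-\sqrt2\,\ell_v/\oA$ plus a constant.

Fix such a $z$. Let $\beta_z=(z-v)/|z-v|^2$, let $u$ be the function from \ref{h:corr} with slope $\beta_z$, and let $R=\e^j/n$. By \ref{h:green} and \ref{h:corr},
\[\osc_{B_R(z)}(\ell_v-u)\le C\big(R^2\e^{-2j}+\e^{-3j/4}+R^{1-\delta}\e^{-j}\big)\le CR\e^{-j}/n.\]
By \ref{h:lip}, and \ref{h:corr} at radius $10d$, it follows that
\[\ell_v(p)-\ell_v(q)=\beta_z\cdot(p-q)+O(d\e^{-j}/n)\qquad\text{for }p,q\in B_{10d}(z).\]
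We insert this into $\mathcal T_k$, bounding the error by Lemma \ref{l:tail}, and then apply Lemma \ref{l:weak}. Up to an error $O(d^2\e^{-2j}/n)$, the contribution of $z$ is
\[\frac12\cdot\frac2{\oA^2}\sum_{p,q}\zeta_z(p)\,\eta(\log|p-q|-k)\,(\beta_z\cdot(p-q))^2\,\frac{\oA^2}{2\pi^2|p-q|^4}.\]
The conductivity cancels. Since $\int\eta=1$, the expression equals $(1+O(1/d))\frac1{2\pi}|\beta_z|^2\sum_p\zeta_z(p)$. There are $O(\e^{2j}/d^2)$ points $z$, and summing over them gives
\[\mathcal T_k=\frac1{2\pi}\int_{\e^{j-1}<|x|<\e^j}\frac{\mathrm dx}{|x|^2}+O(1/n)=1+O(1/n).\]
This is \eqref{e:one}, and the proof of Theorem \ref{t:scales} is complete.
\end{proof}

\small
\begin{thebibliography}{CLMS93}
\bibitem[ABKS14]{ABKS14} Y.~An, M.~Baker, G.~Kuperberg and F.~Shokrieh. Canonical representatives for divisor classes on tropical curves and the matrix-tree theorem. \emph{Forum Math. Sigma} 2, 2014.
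\bibitem[ABR20]{ABR20} L.-P.~Arguin, P.~Bourgade and M.~Radziwi{\l}{\l}. The Fyodorov--Hiary--Keating conjecture.~I. arXiv:2007.00988.
\bibitem[AD18]{AD18} S.~Armstrong and P.~Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} 71, 2018.
\bibitem[AO16]{AO16} L.-P.~Arguin and F.~Ouimet. Extremes of the two-dimensional Gaussian free field with scale-dependent variance. \emph{ALEA} 13, 2016.
\bibitem[BDZ16]{BDZ16} M.~Bramson, J.~Ding and O.~Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69, 2016.
\bibitem[CLMS93]{CLMS93} R.~Coifman, P.-L.~Lions, Y.~Meyer and S.~Semmes. Compensated compactness and Hardy spaces. \emph{J. Math. Pures Appl.} 72, 1993.
\bibitem[CO82]{CO82} J.~L.~Cardy and S.~Ostlund. Random symmetry-breaking fields and the XY model. \emph{Phys. Rev. B} 25, 1982.
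\bibitem[D97]{D97} T.~Delmotte. In\'egalit\'e de Harnack elliptique sur les graphes. \emph{Colloq. Math.} 72, 1997.
\bibitem[DG21]{DG21} P.~Dario and C.~Gu. Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters. \emph{Ann. Probab.} 49, 2021.
\bibitem[dJS23]{dJS23} R.~de Jong and F.~Shokrieh. Tropical moments of tropical Jacobians. \emph{Canad. J. Math.} 75, 2023. arXiv:1810.02639.
\bibitem[DRZ17]{DRZ17} J.~Ding, R.~Roy and O.~Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45, 2017.
\bibitem[F19]{F19} M.~Fels. Extremes of the 2d scale-inhomogeneous discrete Gaussian free field: sub-leading order and exponential tails. arXiv:1910.09915.
\bibitem[FZ12]{FZ12} M.~Fang and O.~Zeitouni. Slowdown for time inhomogeneous branching Brownian motion. \emph{J. Stat. Phys.} 149, 2012.
\bibitem[GS20]{GS20} C.~Garban and A.~Sep\'ulveda. Statistical reconstruction of the Gaussian free field and KT transition. arXiv:2002.12284.
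\bibitem[JW82]{JW82} S.~Janson and T.~Wolff. Schatten classes and commutators of singular integral operators. \emph{Ark. Mat.} 20, 1982.
\bibitem[LL10]{LL10} G.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem[M15]{M15} B.~Mallein. Maximal displacement of a branching random walk in time-inhomogeneous environment. \emph{Stochastic Process. Appl.} 125, 2015.
\bibitem[MZ16]{MZ16} P.~Maillard and O.~Zeitouni. Slowdown in branching Brownian motion with inhomogeneous variance. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52, 2016.
\bibitem[RB97]{RB97} H.~Rieger and U.~Blasum. Ground-state properties of solid-on-solid models with disordered substrates. \emph{Phys. Rev. B} 55, 1997.
\bibitem[SZ22]{SZ22} F.~Schweiger and O.~Zeitouni. The maximum of log-correlated Gaussian fields in random environment. arXiv:2205.07210.
\bibitem[TD90]{TD90} J.~Toner and D.~P.~DiVincenzo. Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder. \emph{Phys. Rev. B} 41, 1990.
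\bibitem[ZLF99]{ZLF99} C.~Zeng, P.~L.~Leath and D.~S.~Fisher. Absence of two-dimensional Bragg glasses. \emph{Phys. Rev. Lett.} 82, 1999.
\bibitem[ZMS96]{ZMS96} C.~Zeng, A.~A.~Middleton and Y.~Shapir. Ground-state roughness of the disordered substrate and flux lines in $d=2$. \emph{Phys. Rev. Lett.} 77, 1996.
\end{thebibliography}
\end{document}
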